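# Counting analytic newvectors and oldvectors for GLₙ(ℝ) and GLₙ(ℂ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jana and Nelson showed that a generic θ-tempered unitary representation of GLₙ(ℝ) has an almost invariant vector at the level of its analytic conductor. We treat the whole generic unitary dual of GLₙ(ℝ) and GLₙ(ℂ), and allow an independent level in each row. We determine when almost invariant vectors exist and, up to constants uniform in the representation and the level, how many there are. The answer is given by a count of Gelfand–Tsetlin patterns. We deduce an archimedean form of Reeder's oldform formula, and the rapid decay of trace and Bessel distributions predicted by Jana and Nelson.

## 1. Introduction

### 1.1 Notation

Let $F=\mathbb R$ or $\mathbb C$, $d=[F:\mathbb R]$, $n\ge2$, $G=\mathrm{GL}_n(F)$ and $\mathfrak g=M_n(F)$. Let $\mathbf K$ be $\mathrm O(n)$ or $\mathrm U(n)$, with its Haar probability measure. Matrices carry the operator norm, $|\cdot|$ is the ordinary modulus, and logarithms are to base 2. Implied constants depend only on $n$ and on any subscripts.

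Let $\pi$ be an irreducible unitary representation of $G$ with infinitesimal character $\mu=(\mu_1,\dots,\mu_n)$. For $F=\mathbb C$ we use the first factor of $\mathfrak g\otimes_{\mathbb R}\mathbb C=\mathfrak{gl}_n(\mathbb C)^2$. Put
$$T_j=\max(1,|\mu_j|),\qquad T_1\le\dots\le T_n,\qquad Q=T_1\cdots T_n .$$
For generic $\pi$, the analytic conductor satisfies $C(\pi)\asymp Q^d$.

A *level* is a tuple $\mathbf X$ of reals $1\le X_1\le\dots\le X_n$. For $0<\tau<1$ put
$$D=\mathrm{diag}(X_1,\dots,X_n),\qquad K(\mathbf X,\tau)=\{g\in G:\|D(g-1)\|<\tau\}.$$
For $\mathbf X=(1,\dots,1,X)$ this is, up to the choice of norm, the set $K_1(X,\tau)$ of [JN]. A unit vector $v$ is *$(\mathbf X,\tau)$-invariant* if $\|\pi(g)v-v\|\le1$ for all $g\in K(\mathbf X,\tau)$.

### 1.2 Previous results

The best results I know for $K_1(X,\tau)$ and general $n$ are those of Jana and Nelson [JN]; for $n=2$ see also [N1, Appendix B]. They take $F=\mathbb R$, fix $\theta<1/2$, and assume that $\pi$ is generic and $\theta$-tempered. With constants depending on $\theta$, they prove the following.

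* For each $\delta>0$ there is $\tau>0$ such that some unit vector is moved less than $\delta$ by $K_1(C(\pi),\tau)$. A pointwise version holds in the Whittaker model (Theorems 1 and 7).
* There are boundedly many orthogonal vectors of this kind, and none at much smaller levels (Theorems 2 and 6).
* The trace and Bessel distributions of a normalized majorant of $K_1(X,\tau)$ are $O((C(\pi)/X)^{-n\sigma})$ for $0<\sigma<1/2-\theta$ (Theorem 8). They expect arbitrary polynomial decay, and identify conductor dropping as the obstacle (Remark 4).

The principal level $(X,\dots,X)$ is accessible to the microlocal calculus of [NV, N2]. At that level, over $\mathbb R$, Assing and Jana [AJ] prove the lower bound $\gg X^{n(n-1)/2}$ for a Bessel distribution.

Over $p$-adic fields, Reeder [Re] showed that a generic representation of conductor exponent $c$ has $\binom{m-c+n-1}{n-1}$ independent $K_1(\mathfrak p^m)$-fixed vectors for $m\ge c$. Levels depending on the row were studied by Atobe, Kondo and Yasuda [AKY].

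### 1.3 New results

Define
$$\kappa=\max_{1\le k\le n}\Big(\frac{T_n\cdots T_{n-k+1}}{X_n\cdots X_{n-k+1}}\Big)^{1/k}.$$
The condition $\kappa\le1$ has the form of Weyl's inequalities between eigenvalues and singular values.

A *Gelfand–Tsetlin pattern* is an array $(x^{(j)}_i)_{1\le i\le j\le n}$ with $x_i^{(j)}\le x_i^{(j-1)}\le x^{(j)}_{i+1}$. Its top row is $x^{(n)}$, and its weight is $w_j=\sum_i x^{(j)}_i-\sum_i x_i^{(j-1)}$. Let $S(x,t)$ be the number of integral patterns with top row $x$ and $w_j\ge t_j$ for all $j$. Set
$$M(\pi,\mathbf X)=S(x,t)\prod_{i=1}^nX_i^{d(n-i)},\qquad x_i=\lceil\log X_i\rceil,\quad t_j=\lfloor\log T_j\rfloor .$$

**Theorem A.** *Let $\pi$ be any generic irreducible unitary representation of $G$, and let $\mathbf X$ be any level.*

*(a) If $\kappa\le1$, then $M(\pi,\mathbf X)\ge1$, and there is a subspace $V\subset\pi$ with $\dim V\gg M(\pi,\mathbf X)$ such that*
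$$\|\pi(g)v-v\|\ll\|D(g-1)\|\,\|v\|\qquad(v\in V,\ g\in G).$$

*(b) If $\kappa\le1$, every orthonormal family of $(\mathbf X,\tau)$-invariant vectors has $\ll\tau^{-2n^2}M(\pi,\mathbf X)$ members.*

*(c) If an $(\mathbf X,\tau)$-invariant vector exists, then $\kappa\ll1/\tau$. This part does not require genericity.*

Thus, when $\kappa\le 1$ and $\tau$ is small and fixed, the maximal number of orthonormal $(\mathbf X,\tau)$-invariant vectors is $\asymp_\tau M(\pi,\mathbf X)$.

For $\mathbf X=(1,\dots,1,X)$, the condition $\kappa\le1$ means $X\ge Q$. Patterns then correspond bijectively to weights $w\in\mathbb Z_{\ge0}^n$ with sum $x_n$. So for $X\ge Q$,
$$M(\pi,\mathbf X)=\binom{x_n-\sum t_j+n-1}{n-1}\asymp\big(1+\log(X/Q)\big)^{n-1}. \tag{1}$$
This is the archimedean form of Reeder's formula.

The single case $X=Q$ already gives [JN, Theorem 1] with no dependence on $\theta$, over both fields, and with the linear rate $\delta\ll\tau$. To pass to their formulation with $K_0$, replace $g$ by $g/g_{nn}$. Genericity cannot be dropped in (a), as the characters $|\det|^{it}$ show.

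In the next two theorems $D=\mathrm{diag}(1,\dots,1,X)$. Let $P$ be the group of matrices with last row $(0,\dots,0,1)$, let $N_n$ be the upper unitriangular group, and let $\psi(u)=\exp(2\pi i\,\mathrm{tr}_{F/\mathbb R}\sum u_{j,j+1})$. We realize $\pi$ in its $\psi$-Whittaker model with the norm of $L^2(N_n\backslash P)$, which is $G$-invariant [Ba]. The Bessel distribution is
$$J_\pi(f)=\sum_W(\pi(f)W)(1)\overline{W(1)},$$
summed over an orthonormal basis.

Call a family $f_X\in C_c^\infty(G)$, $X\ge1$, *adapted* if its iterated left and right derivatives of each fixed order $\ge 0$, along elements $D^{-1}A$ with $\|A\|\le1$, are bounded in $L^1(G)$ uniformly in $X$. For small $\tau$, the normalized majorants of $K_1(X,\tau)$ in [JN] are adapted (§6).

**Theorem B.** *Let $(f_X)$ be adapted. For every generic irreducible unitary $\pi$, every $X\ge1$ and every $N\ge0$,*
$$\|\pi(f_X)\|_{\rm trace}\ll_{f,N}\frac{(1+\log^+(X/Q))^{n-1}}{(1+Q/X)^{N}},\qquad J_\pi(f_X)\ll_{f,N}(1+Q/X)^{-N}.$$

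This proves the expectation in [JN, Remark 4], including the conductor-dropping cases. The power of the logarithm is optimal by Theorem A(a) and (1).

We also strengthen the Whittaker form [JN, Theorem 7]. Fix a smooth left $(N_n,\psi)$-equivariant function $\eta$ on $P$, compactly supported modulo $N_n$. By [Ja, Proposition 5] and [Ke], each generic irreducible unitary $\pi$ contains a unique smooth $W$ with $W|_P=\eta$.

**Theorem C.** *Let $X\ge Q$. For $\|A_1\|,\dots,\|A_l\|\le1$,*
$$\|d\pi(D^{-1}A_1)\cdots d\pi(D^{-1}A_l)W\|\ll_{\eta,l}1 .$$
*For $\tau\le1/2$, $g\in K_1(X,\tau)$ and $p$ in a compact set $\Omega\subset P$,*
$$\|\pi(g)W-W\|+|W(pg)-W(p)|\ll_{\eta,\Omega}\tau .$$

The guiding principle, taken from [NV], is that vectors are counted by symplectic volume. We compute the relevant volume in §§2–3 and convert it into a count in §§4–5. The determinant method in §7 follows an idea from Nelson's analysis of the Kirillov model in [N2].

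## 2. Counting patterns

The number of integral patterns with top row $x$ and weight $w$ is a Kostka number. It is symmetric in $w$, and it is positive exactly when $x$ majorizes $w$. In particular $S(x,t)$ is symmetric in $t$. Writing $x+r$ for the result of adding an integer $r$ to every entry, we also have $S(x+r,t)=S(x,t-r)$.

**Lemma 1.** *(i) If $\kappa\le1$, then $S(x,t)\ge1$.*

*(ii) If $S(x,t)\ge1$, then $S(x,t-r)\ll(1+r)^{n(n-1)/2}S(x,t)$ for all integers $r\ge0$.*

*Proof.* (i) We have $\sum_{j\ge k}t_j\le\sum_{j\ge k}x_j$ for all $k$. Among nondecreasing integral vectors $w\ge t$ satisfying the same inequalities, choose one with $\sum w_j$ maximal.

Suppose $\sum w_j<\sum x_j$, and let $p$ be the last index with $w_p=w_1$. Since $w_p$ cannot be raised, equality holds for some $k\le p$. Then $w_k\ge x_k$, so $w_j=w_k\ge x_j$ for $j<k$. This gives $\sum w_j\ge\sum x_j$, a contradiction. Hence $x$ majorizes $w$.

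(ii) We use the sensitivity argument of integer programming; compare [CGST]. The number $S(x,t)$ counts the solutions $z\in\mathbb Z^{n(n-1)/2}$ of a system $L_\nu(z)\ge b_\nu$, where the integral linear forms $L_\nu$ depend only on $n$. Fix a solution $z_0$. Let $z$ be counted by $S(x,t-r)$, so that $L_\nu(z)\ge b_\nu-r$ for all $\nu$.

Prescribing a weak sign for every $L_\nu$ gives finitely many rational cones. The lattice points of each cone form a finitely generated monoid, by Gordan's lemma. Write $z_0-z$ as a sum of generators for a cone containing it.

For each inequality violated by $z$, at most $r$ of these summands make up the deficit. Add all the summands so selected to $z$. This repairs the violated inequalities. It preserves the others, because every $L_\nu$ stays between $L_\nu(z)$ and $L_\nu(z_0)$. So $z$ is within $O(r)$ of a solution. ∎

## 3. Volumes of coadjoint orbits

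For $h\in G$ with $\|h\|\le1$, let $M(h)=M(\pi,\mathbf X)$, where the $1/X_i$ are the singular values of $h$.

For nonnegative functions of such $h$, write $\mathcal F\preceq\mathcal G$ if $\mathcal F(h)\le2^c\mathcal G(2^{-c}h)$ for all $h$, with an integer $c\ge0$ depending only on $n$. Write $\mathcal F\approx\mathcal G$ if both directions hold. All the functions compared below are nondecreasing under $h\mapsto h/2$. Permuting the $T_j$, or changing them by bounded factors, replaces $M$ by an equivalent function.

### 3.1 A model integral

Write $g\in G$ as $bk$, where $k\in\mathbf K$ and $b$ is lower triangular with positive diagonal entries $a_1(g),\dots,a_n(g)$. Put
$$\mathcal U(h)=\int_{\mathbf K}\prod_{j=1}^na_j(kh)^{-d(n-j)}\,\mathbf 1[T_ja_j(kh)\le1]\,dk .$$

**Lemma 2.** *For any $T_1,\dots,T_n\ge1$, in any order, $\mathcal U\approx M$.*

*Proof.* Let $H_j$ be the leading $j\times j$ block of $khh^*k^{-1}$. Write its eigenvalues as $(X_i^{(j)})^{-2}$, with $X^{(j)}_i$ nondecreasing in $i$. By Cauchy interlacing, $\mathsf P(k)=(\log X_i^{(j)})$ is a real pattern. Since $\det H_j=(a_1\cdots a_j)^2$, its weight is $(-\log a_j(kh))_j$.

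Let $\omega$ be the measure $\prod a_j(kh)^{-d(n-j)}dk$. We claim that for some $c=c(n)\ge1$, every integral pattern $\mathsf p$ with top row $x$ satisfies
$$\omega\{k:\|\mathsf P(k)-\mathsf p\|_\infty\le c\}\asymp\prod_iX_i^{d(n-i)}. \tag{2}$$
The sets in (2) have bounded overlap. They cover $\mathbf K$, because rounding up preserves interlacing. On each of them the weight of $\mathsf P(k)$ is within $O(1)$ of the weight of $\mathsf p$. So (2) implies the lemma.

*One step.* Suppose $X_i\asymp2^{x_i}$, and let $y\in\mathbb Z^{n-1}$ interlace $x$. Let $u$ be a uniformly random unit vector in $F^n$. Let $Y_1^{-2}\ge\dots\ge Y_{n-1}^{-2}$ be the eigenvalues of the compression of $\mathrm{diag}(X_i^{-2})$ to $u^\perp$. Summing the principal $j\times j$ minors of $\mathrm{diag}(X_i^{-2})(1-uu^*)$ gives
$$(Y_1\cdots Y_j)^{-2}\asymp\sum_{|I|=j}\ \sum_{l\notin I}|u_l|^2\prod_{i\in I}2^{-2x_i}. \tag{3}$$
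Put $r_l=\prod_{i<l}2^{x_i-y_i}$, so $r_1=1$. Interlacing says that $r_l$ is nonincreasing and $2^{x_l}r_l$ is nondecreasing.

If $Y_i\asymp2^{y_i}$ for all $i$, the term $I=\{1,\dots,j\}$, $l=j+1$ of (3) shows that $|u_{j+1}|\ll r_{j+1}$.

Conversely, suppose $|u_l|\asymp r_l$ for all $l$. That same term then dominates (3) up to a constant: use the monotonicity of $r_l$ when $l>j$, and that of $2^{x_l}r_l$ when $l\le j$. Hence $Y_i\asymp2^{y_i}$ for all $i$.

The event $\{|u_l|\ll r_l\text{ for all }l\}$ has probability $\ll\prod r_l^d$, since its cone in the unit ball lies in a box with sides $O(r_l)$. The radial projection of $\{z:r_l/2\le|z_l|\le r_l\text{ for all }l\}$ has probability $\gg\prod r_l^d$, and on it $|u_l|\asymp r_l$. Therefore, for any sufficiently large fixed $c'$,
$$\Pr\big(\|\log Y-y\|_\infty\le c'\big)\asymp_{c'}\prod_l r_l^d=\prod_{i<n}2^{d(n-i)(x_i-y_i)}. \tag{4}$$

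*Iteration.* Conditionally on the spectra of $H_n,\dots,H_j$, the matrix $H_j$ is uniformly distributed on its orthogonal or unitary conjugacy class. So (4) applies at each step. For the lower bound we enlarge the tolerance at each step, and take $c$ to be the last tolerance.

If $\mathsf p=(x_i^{(j)})$, the density of $\omega$ on the set in (2) is $\asymp\prod_{j<n}2^{d\sum_ix_i^{(j)}}$. Put $\rho_j=2^{d\sum_i(j-i)x_i^{(j)}}$. The factor (4) for the step from $j$ to $j-1$, multiplied by $2^{d\sum_ix_i^{(j-1)}}$, is $\rho_j/\rho_{j-1}$. The product telescopes to $\rho_n$, which proves (2). ∎

### 3.2 The orbit volume

Let $\pi$ be generic and unitary. By the classification of the unitary dual [Vo], its character is that of a representation induced from a lower block triangular parabolic $LU$, with inducing data $\bigotimes_i\sigma_i|\det|^{s_i}$ and $s_i\in[-1,1]$. Each $\sigma_i$ is of one of the following two kinds, and we attach to it a set $O_i$ with a measure.

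* A character $(z/|z|)^\ell|z|^{i\nu}$, with $\nu\in\mathbb R$, and with $\ell\in\{0,1\}$ if $F=\mathbb R$. Then $O_i$ is the point $\nu$ if $F=\mathbb R$, or the point $\nu-i\ell$ if $F=\mathbb C$, with mass 1.
* A discrete series of $\mathrm{GL}_2(\mathbb R)$ of lowest weight $\ell+1\ge2$, twisted by $|\det|^{i\nu}$. Then $O_i=\{\xi:\mathrm{tr}\,\xi=2\nu,\ \det\xi=\nu^2+\ell^2/4\}$. Its symplectic measure is an absolute constant times $d\xi_{11}d\xi_{21}/|\xi_{21}|$.

Put $\langle\xi,Y\rangle=\mathrm{Re}\,\mathrm{tr}(\xi Y)$, and let $\mathrm{jac}$ be the Jacobian of $\exp$. Kirillov's formula [Ro] is the identity of distributions
$$\mathrm{jac}(Y)^{1/2}\,\Theta_{\sigma_i}(e^Y)=\int_{O_i}e^{i\langle\xi,Y\rangle}d\xi, \tag{5}$$
valid on a neighbourhood of $0$ independent of $\sigma_i$.

The $T_j$ belonging to a block are $\asymp\max(1,|\ell|+|\nu|)$. For $F=\mathbb C$ this holds for both factors of the infinitesimal character.

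With $O=\prod O_i\subset\mathrm{Lie}(L)$ and $\mathfrak u=\mathrm{Lie}(U)$, define
$$\mathcal V(h)=\int_{\mathbf K}\mathrm{vol}\{\xi\in O+\mathfrak u:\|\xi kh\|\le1\}\,dk .$$

**Proposition 3.** $\mathcal V\approx M$.

*Proof.* We may list the $T_j$ in block order. We may also replace those of each block by the power $T=2^t$ satisfying $T/2<\max(1,|\ell|+|\nu|)\le T$.

Let $\mathcal V_i(b)=\mathrm{vol}\{\xi\in O_i:\|\xi b\|\le1\}$. Let $\mathcal U_i$ and $M_i$ be the analogues of $\mathcal U$ and $M$ for the $i$-th block.

*Step 1: $\mathcal V_i\approx\mathcal U_i$.* For a character this is immediate, since $|b|\le1$. For a discrete series it suffices, by Lemma 2, to prove $\mathcal V_i\approx M_i$.

Both functions are bi-invariant under $\mathrm O(2)$. After rounding singular values we may assume $b=\mathrm{diag}(1/X_1,1/X_2)$ with $X_j=2^{x_j}$. Put $H=\max(X_1,T)$. Counting patterns gives
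$$M_i(b)=X_1\Big(1+\log\frac{X_1X_2}{H^2}\Big)\,\mathbf 1[T^2\le X_1X_2].$$

Up to $\approx$, we may replace $\mathcal V_i$ by the volume $\mathcal B(b)$ of the part of $O_i$ where the entries of column $j$ are at most $X_j$ in modulus. On $O_i$ we have $-\xi_{12}\xi_{21}=p(\xi_{11})$, where $p(z)=(z-\nu)^2+\ell^2/4$. Hence
$$\mathcal B(b)\asymp\int_{|z|\le X_1,\ |2\nu-z|\le X_2}\log^+\frac{X_1X_2}{p(z)}\,dz .$$

If $\mathcal B(b)\neq0$, then $T^2/20\le\nu^2+\ell^2/4\le2X_1X_2$. Moreover
$$\int_{|z|\le X_1}\log^+\frac{H^2}{p(z)}\,dz\ll X_1 .$$
Indeed, if $T\le100X_1$ we use $p(z)\ge(z-\nu)^2$, and otherwise $p(z)\gg T^2$ throughout. Therefore $\mathcal B(b)\ll M_i(b/8)$.

Conversely, let $T^2\le X_1X_2$. For $|z|\le X_1$ we have $p(z)\le5H^2$ and $|2\nu-z|\le3X_2$. Therefore $\mathcal B(b/4)\gg M_i(b)$.

*Step 2: assembling the blocks.* Write $kh=bk'$ as in §3.1, and let $b_i$ be the diagonal blocks of $b$. For $\xi=(\xi_i)+Z\in O+\mathfrak u$, the diagonal blocks of $\xi b$ are $\xi_ib_i$. Its $\mathfrak u$-component is an affine function of $Z$ with Jacobian
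$$\mathcal J(b)=\prod_i|\det b_i|^{\,d\,n_{>i}},$$
where $n_{>i}$ is the number of rows below block $i$. Integrating over $Z$ and using Step 1, we get
$$\mathcal V(h)\approx\int_{\mathbf K}\mathcal J(b)^{-1}\prod_i\mathcal V_i(b_i)\,dk\approx\int_{\mathbf K}\mathcal J(b)^{-1}\prod_i\mathcal U_i(b_i)\,dk .$$

The last integral equals $\mathcal U(h)$. To see this, replace $k$ by $k_Lk$ in the definition of $\mathcal U$, and average over $k_L=(k_i)\in\mathbf K\cap L$. The numbers $a_j(k_Lkh)$ are those of the blocks $k_ib_i$. The product $\prod a_j^{d(n-j)}$ is $\mathcal J(b)$ times the corresponding products for the blocks. Lemma 2 now finishes the proof. ∎

## 4. Smoothing operators and their traces

For $\phi\in C_c^\infty(\mathfrak g)$ put
$$\pi_h(\phi)=\int_{\mathfrak g}\phi(A)\pi(e^{hA})\,dA,\qquad\widehat\phi(\xi)=\int_{\mathfrak g}\phi(A)e^{i\langle\xi,A\rangle}dA .$$
A *bounded family* will mean a family of smooth functions supported in $\{\|A\|\le3\}$ and bounded in every $C^k$ norm.

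Fix a smooth $\phi_0\ge0$ of integral 1, supported in the unit ball, with $\widehat\phi_0\ge0$ everywhere and $\widehat\phi_0\ge1/2$ on the unit ball. The additive convolution square of a narrow even bump function will do.

**Lemma 4.** *There is $\epsilon_0=\epsilon_0(n)\in(0,1/2]$ with the following property. For any unitary $\pi$, $\|h\|\le\epsilon_0$ and $\|A_i\|\le1$, the operators*
$$\pi_h(\phi_0)^*\pi_h(\phi_0)\quad\text{and}\quad d\pi(hA_1)\cdots d\pi(hA_l)\,\pi_h(\phi_0)$$
*have the form $\pi_h(\phi)$, with $\phi$ in a bounded family depending only on $n$ and $l$.*

*Proof.* We have $[hA,hA']=h(AhA'-A'hA)$. The Campbell–Hausdorff formula therefore gives $e^{hA}e^{hA'}=e^{h\,m_h(A,A')}$. Here $m$ is real analytic in $(h,A,A')$ for small $h\in\mathfrak g$ and $\|A\|,\|A'\|<4$, and $m_0(A,A')=A+A'$.

For small $h$ and $\|A\|\le 1$, the map $A'\mapsto m_h(A,A')$ is thus a diffeomorphism of the ball of radius 2 onto its image. All derivatives of it and of its inverse are uniformly bounded. Changing variables proves the first assertion.

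Make the same change of variables in $\pi(e^{shA_l})\pi_h(\phi_0)$ and differentiate at $s=0$. This applies to $\phi_0$ a first-order differential operator whose coefficients are bounded in every $C^k$ norm. Iterating proves the second assertion. ∎

Now let $\pi$ be generic and suppose $\kappa\le1$. For integers $r\ge0$ put $h_r=2^{-r}D^{-1}$ and $M_r=M(h_r)$. Lemma 1 gives
$$1\le M_r\le M_{r+j}\ll2^{2n^2j}M_r\qquad(r,j\ge0). \tag{6}$$
By Proposition 3 and (6), $\mathcal V(h_r)\asymp M_r$ for all $r$ larger than a constant depending on $n$.

**Lemma 5.** *There is $r_0=r_0(n)$, with $2^{-r_0}\le\epsilon_0$, such that uniformly for $r\ge r_0$ and for $\phi$ in any fixed bounded family,*
$$|\mathrm{tr}\,\pi_{h_r}(\phi)|\ll M_r,\qquad \mathrm{Re}\,\mathrm{tr}\,\pi_{h_r}(\phi_0)\gg M_r .$$

*Proof.* The formula for an induced character [Kn, Chapter X, §3] is
$$\mathrm{tr}\,\pi(f)=c\int_{\mathbf K}\int_L\int_Uf(k^{-1}luk)\,\delta(l)^{1/2}\,\Theta(l)\,du\,dl\,dk .$$
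Here $\delta$ is the modular character and $\Theta$ is the character of the inducing representation. In this proof $c$ denotes positive constants depending only on the parabolic and the measures.

Take $f$ supported near $1$, write $lu=e^Y$ with $Y\in\mathfrak q=\mathrm{Lie}(LU)$, and insert (5). Collect the Jacobians, $\delta^{1/2}$ and the factors $|\det|^{s_i}$ into one function $\beta(Y)$. Extend $\beta$ to a neighbourhood of $0$ in $\mathfrak g$ by linear projection to $\mathfrak q$. Then $\beta(0)=1$. Since $|s_i|\le1$, all derivatives of $\beta$ are bounded on a fixed neighbourhood of $0$, uniformly in $\pi$.

The annihilator of $\mathfrak q$ under $\langle\,,\rangle$ is $\mathfrak u$. Fourier inversion therefore gives, for small $\|h\|$,
$$\mathrm{tr}\,\pi_h(\phi)=c\int_{\mathbf K}\int_{O+\mathfrak u}\widehat{\phi\beta_{k,h}}\,(k^{-1}\xi kh)\,d\xi\,dk,\qquad\beta_{k,h}(A)=\beta(khAk^{-1}). \tag{7}$$

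Dyadic decomposition and (6) give
$$\int_{\mathbf K}\int_{O+\mathfrak u}(1+\|\xi kh_r\|)^{-2n^2-1}d\xi\,dk\ll\sum_{j\ge0}2^{-(2n^2+1)j}\,\mathcal V(h_{r+j})\ll M_r .$$
The functions $\phi\beta_{k,h_r}$ form a bounded family, so their Fourier transforms decay rapidly and uniformly. This proves the upper bound.

The functions $2^r\phi_0\cdot(\beta_{k,h_r}-1)$ also form a bounded family. So for $\phi=\phi_0$, replacing $\beta_{k,h_r}$ by $1$ in (7) costs $O(2^{-r}M_r)$. What remains is at least $c\,\mathcal V(h_r)/2\gg M_r$, by the choice of $\phi_0$. Taking $r_0$ large proves the lower bound. ∎

## 5. Proof of Theorem A

If $v$ is $(\mathbf X,\tau)$-invariant, then $\mathrm{Re}\langle\pi(g)v,v\rangle\ge1/2$ on $K(\mathbf X,\tau)$. If $h=\epsilon D^{-1}$ with $0<\epsilon\le\tau/2$, then $e^{hA}\in K(\mathbf X,\tau)$ for $\|A\|\le1$. Hence
$$\|\pi_h(\phi_0)v\|\ge1/2. \tag{8}$$

### Part (b)

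Take the least $r\ge r_0$ with $2^{-r}\le\tau/2$, and put $B=\pi_{h_r}(\phi_0)$. If there are $m$ orthonormal $(\mathbf X,\tau)$-invariant vectors, then (8), Lemmas 4 and 5, and (6) give
$$m/4\le\mathrm{tr}\,B^*B\ll M_r\ll\tau^{-2n^2}M_0 .$$

### Part (a)

We begin with a construction valid at every level. Let $A_\alpha$ be the standard real basis of $\mathfrak g$, and put
$$Z_\alpha=d\pi(D^{-1}A_\alpha),\qquad\Delta=1-\sum_\alpha Z_\alpha^2 .$$
By [Ne], $\Delta$ is essentially self-adjoint on the smooth vectors, and any vector in the domain of all powers of its closure is smooth. For $R\ge1$, let $V_R$ be the spectral subspace for $[1,R^2]$. Each $v\in V_R$ is smooth and satisfies $\|Z_\alpha v\|\le R\|v\|$.

Let $g=1+D^{-1}A$ with $\|A\|\le1/2$, and put $g_s=1+sD^{-1}A$ for $0\le s\le1$. Then
$$\frac d{ds}\pi(g_s)v=\pi(g_s)\,d\pi(D^{-1}A_s)v,\qquad A_s=(1+sAD^{-1})^{-1}A,\quad\|A_s\|\le2\|A\|. \tag{9}$$
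Integrating, and using the trivial bound when $\|A\|>1/2$, we obtain
$$\|\pi(g)v-v\|\ll R\,\|D(g-1)\|\,\|v\|\qquad(v\in V_R,\ g\in G). \tag{10}$$
In particular, the unit vectors of $V_R$ are $(\mathbf X,c/R)$-invariant for some $c=c(n)\in(0,1)$.

Now suppose $\kappa\le1$. Part (b) gives $\dim V_R\ll R^{2n^2}M_0$. So $\Delta$ has an orthonormal eigenbasis $v_i$, with eigenvalues $\lambda_i^2$, where $\lambda_i\ge1$.

Put $B=\pi_{h_{r_0}}(\phi_0)$. By Lemma 4, $\|\Delta^{n^2+1}B\|\ll1$, so $|\langle Bv_i,v_i\rangle|\ll\lambda_i^{-2n^2-2}$. Lemma 5 now gives
$$M_0\ll|\mathrm{tr}\,B|\ll\dim V_R+\sum_{\lambda_i>R}\lambda_i^{-2n^2-2}\ll\dim V_R+R^{-2}M_0 .$$
For $R$ large in terms of $n$ alone, it follows that $\dim V_R\gg M_0$. Take $V=V_R$ and apply (10).

### Part (c)

Let $E_{ij}$ be the standard generators of the first factor $\mathfrak{gl}_n(\mathbb C)$ of $\mathfrak g\otimes_{\mathbb R}\mathbb C$. The Capelli determinant
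$$\mathcal C(z)=\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\,m_{1,\sigma(1)}\cdots m_{n,\sigma(n)},\qquad m_{ij}=E_{ij}+\Big(z+i-\frac{n+1}2\Big)\delta_{ij},$$
is central in the enveloping algebra. It acts on smooth vectors by $\prod_j(z+\mu_j)=\sum_ke_k(\mu)z^{n-k}$ [Mo, §7.1].

The coefficient of $z^{n-k}$ in $\mathcal C(z)$ is a fixed linear combination of monomials of degree at most $k$ in the $E_{ij}$. In each monomial the row indices are distinct.

Let $v$ be $(\mathbf X,\tau)$-invariant, and put $v'=\pi_h(\phi_0)v$ with $h=\epsilon_0\tau D^{-1}$. Then $\|v'\|\ge1/2$ by (8). Lemma 4 gives
$$\|E_{i_1j_1}\cdots E_{i_lj_l}v'\|\ll\tau^{-l}X_{i_1}\cdots X_{i_l}\qquad(l\le n).$$
Applying the coefficient of $z^{n-k}$ to $v'$ yields
$$|e_k(\mu)|\ll\tau^{-k}\Pi_k,\qquad\Pi_k=X_n\cdots X_{n-k+1}.$$

Fix $k$ and put $\rho=X_{n-k+1}/\tau\ge1$. The quantity $(\tau\rho)^{-l}\Pi_l$ is largest at $l=k$. By Jensen's formula, the Mahler measure of a polynomial is at most the sum of the moduli of its coefficients. Hence
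$$T_n\cdots T_{n-k+1}\le\rho^k\prod_j\max(1,|\mu_j|/\rho)\le\rho^k\sum_{l=0}^n|e_l(\mu)|\rho^{-l}\ll\tau^{-k}\Pi_k .$$
Thus $\kappa\ll1/\tau$. ∎

## 6. Proof of Theorem B

Take $\mathbf X=(1,\dots,1,X)$, and let $\Delta$ and $V_R$ be as in §5. Put $\mathcal L=(1+\log^+(X/Q))^{n-1}$.

By (10), the unit vectors of $V_R$ are $(\mathbf X,c/R)$-invariant. They remain so when $X$ is increased to $\max(X,Q)$. Hence $\dim V_R\ll R^{2n^2}\mathcal L$, by Theorem A(b) and (1).

By Theorem A(c), $V_R\ne0$ forces $R\gg\kappa\ge(Q/X)^{1/n}$. Therefore, for integers $m>n^2$,
$$\|\Delta^{-m}\|\ll_m(1+Q/X)^{-2m/n},\qquad\mathrm{tr}\,\Delta^{-m}\ll_m\mathcal L\,(1+Q/X)^{-2(m-n^2)/n}.$$
Adaptedness gives $\|\Delta^m\pi(f_X)\|\ll_{f,m}1$. Writing $\pi(f_X)=\Delta^{-m}\cdot\Delta^m\pi(f_X)$ proves the trace norm bound. It also proves the operator norm bound
$$\|\pi(f_X)\|\ll_{f,N}(1+Q/X)^{-N}. \tag{11}$$

For the Bessel distribution we use the local Sobolev inequality on $N_n\backslash P$. For smooth $W\in\pi$ and compact $\Omega\subset P$,
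$$|W(p)|\ll_\Omega\sum_u\|uW\|\qquad(p\in\Omega), \tag{12}$$
where $u$ runs over a fixed finite set of monomials in $\mathrm{Lie}(P)$. This estimate is independent of $\pi$. By Hahn–Banach there are vectors $v_u$ of norm $O(1)$ such that $W(1)=\sum_u\langle uW,v_u\rangle$ for all smooth $W$.

Write $u\,\pi(f_X)=\pi(f_{X,u})$. The functional $W\mapsto(\pi(f_X)W)(1)$ is represented by the smooth vector $w=\sum_u\pi(f_{X,u})^*v_u$, and $J_\pi(f_X)=\overline{w(1)}$. So (12) gives
$$|J_\pi(f_X)|\ll\sum_{u,u'}\|u'\,\pi(f_{X,u})^*\| .$$
Each operator here is the adjoint of $\pi(f'_X)$, where $f_X'$ is obtained from $f_X$ by left and right derivatives along $\mathrm{Lie}(P)$. Since $D^{-1}A=A$ on $\mathrm{Lie}(P)$, the family $f'_X$ is adapted. Now apply (11). ∎

**The majorants of [JN] are adapted.** For small $\tau$, the support and derivative conditions of [JN] say, after a uniformly smooth change of coordinates, that
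$$f_X(1+D^{-1}A)=X^n\phi_X(A),$$
where $(\phi_X)$ is a bounded family supported in $\{\|A\|\le1/2\}$. Haar measure there is $\asymp X^{-n}dA$. In the coordinate $A$, left and right differentiation along $D^{-1}A_0$ are given by the vector fields $A_0+A_0D^{-1}A$ and $A_0+AD^{-1}A_0$. These are affine with bounded coefficients, so the family is adapted.

## 7. Proof of Theorem C

We show that the last row of $\mathfrak g$ acts on $W|_P$ by differential operators depending *linearly* on the coefficients $e_k(\mu)$. Each of these coefficients is $O(Q)$.

Let $\lambda(W)=W(1)$, and write $\lambda u=\lambda\circ d\pi(u)$. Work in any one factor $\mathfrak{gl}_n(\mathbb C)$ of $\mathfrak g\otimes_{\mathbb R}\mathbb C$, with its own parameter $\mu$. For $b>a$ we have $\lambda E_{ab}=\gamma\,\delta_{b,a+1}\lambda$, where $\gamma=2\pi i$.

Let $\mathfrak r_a$ be the subalgebra spanned by the $E_{ij}$ with $i<a$. We claim that
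$$\lambda uE_{ab}=\gamma\,\delta_{b,a+1}\,\lambda u\qquad(b>a,\ u\in U(\mathfrak r_a)). \tag{13}$$
Let $I$ be the span of the $E_{ib}$ with $i<a$. Then $[\mathfrak r_a,E_{ab}]\subset I$ and $[\mathfrak r_a,I]\subset I$. So $uE_{ab}\in E_{ab}u+I\,U(\mathfrak r_a)$. Since $\lambda I=0$, (13) follows.

By (13), in $\lambda\,\mathcal C(z)$ we may replace every entry $m_{ab}$ with $b>a$ by $\gamma\,\delta_{b,a+1}$. Let $q_j(z)$ be the row determinant of the leading $j\times j$ block of the resulting matrix, with $q_0=1$. It is monic of degree $j$, with coefficients in $U(\mathfrak{gl}_j)$.

A surviving permutation with $\sigma(n)=j$ has $\sigma(a)=a+1$ for $j\le a<n$, and it permutes $\{1,\dots,j-1\}$. Also, $E_{nj}$ commutes with $\mathfrak{gl}_{j-1}$. Therefore
$$\sum_{k=0}^ne_k(\mu)z^{n-k}\,\lambda=\Big(z+\frac{n-1}2\Big)\lambda\,q_{n-1}(z)+\sum_{j=1}^n(-\gamma)^{n-j}\,(\lambda E_{nj})\,q_{j-1}(z).$$
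Compare the coefficients of $z^{n-1},\dots,z^0$ in turn. Since the $q_j$ are monic, descending induction on $j$ gives
$$\lambda E_{nj}=\sum_{k=0}^ne_k(\mu)\,\lambda u_{jk}, \tag{14}$$
with $u_{jk}\in U(\mathfrak r_n)$ independent of $\pi$. Note that $\mathfrak r_n$ lies in the complexification of $\mathrm{Lie}(P)$.

For $p\in P$, $Y\in\mathfrak g$, $u\in U(\mathrm{Lie}(P)_{\mathbb C})$ and any smooth $W$, we have
$$(YW)(p)=\lambda\big((\mathrm{Ad}(p)Y)\,\pi(p)W\big),\qquad\lambda(u\,\pi(p)W)=\big((\mathrm{Ad}(p^{-1})u)W\big)(p).$$
Expand $\mathrm{Ad}(p)Y$ in the $E_{ij}$ of each factor and apply (14). We find that $(YW)|_P$ is obtained from $W|_P$ by a linear combination of finitely many fixed differential operators on $P$. For $\|Y\|\le1$, the coefficients of this combination are $O(Q)$.

Now write $D^{-1}A=A'+A''/X$, where $A'\in\mathrm{Lie}(P)$ and $A''$ is supported in the last row. If $\|A\|\le1$ and $X\ge Q$, then $D^{-1}A$ acts on restrictions to $P$ by a combination of fixed differential operators with coefficients $O(1)$. Applying $l$ such operators to $\eta$ gives a function of size $O_{\eta,l}(1)$, supported in $\mathrm{supp}\,\eta$. This proves the first assertion.

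The bound for $\|\pi(g)W-W\|$ follows from (9). For the pointwise bound, (9) and (12) give
$$\Big|\frac d{ds}W(pg_s)\Big|\ll_\Omega\sum_u\big\|(\mathrm{Ad}(g_s^{-1})u)\,d\pi(D^{-1}A_s)W\big\| .$$
For any $Y\in\mathfrak g$ we have $g_s^{-1}(D^{-1}Y)g_s=D^{-1}Y'$, where $Y'=(1+sAD^{-1})^{-1}Yg_s$ has norm at most $3\|Y\|$. By the first assertion, the right side is therefore $O_\eta(\|A\|)$. Integrating over $0\le s\le1$ completes the proof. ∎

## References

[AJ] E. Assing, S. Jana, *On the spectral aspect density hypothesis and application*, arXiv:2504.12150.

[AKY] H. Atobe, S. Kondo, S. Yasuda, *Local newforms for the general linear groups over a non-archimedean local field*, arXiv:2110.09070.

[Ba] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).

[CGST] W. Cook, A. Gerards, A. Schrijver, É. Tardos, *Sensitivity theorems in integer linear programming*, Math. Programming 34 (1986).

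[Ja] H. Jacquet, *Distinction by the quasi-split unitary group*, Israel J. Math. 178 (2010).

[JN] S. Jana, P. D. Nelson, *Analytic newvectors for GLₙ(ℝ)*, arXiv:1911.01880.

[Ke] A. Kemarsky, *A note on Kirillov model for representations of GLₙ(ℂ)*, arXiv:1412.0406.

[Kn] A. W. Knapp, *Representation Theory of Semisimple Groups*, Princeton University Press, 1986.

[Mo] A. Molev, *Yangians and Classical Lie Algebras*, American Mathematical Society, 2007.

[Ne] E. Nelson, *Analytic vectors*, Ann. of Math. 70 (1959).

[N1] P. D. Nelson, *Eisenstein series and the cubic moment for PGL(2)*, arXiv:1911.06310.

[N2] P. D. Nelson, *Bounds for standard L-functions*, arXiv:2109.15230.

[NV] P. D. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).

[Re] M. Reeder, *Old forms on GLₙ*, Amer. J. Math. 113 (1991).

[Ro] W. Rossmann, *Kirillov's character formula for reductive Lie groups*, Invent. Math. 48 (1978).

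[Vo] D. Vogan, *The unitary dual of GL(n) over an archimedean field*, Invent. Math. 83 (1986).
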